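# Automorphism groups of universal Coxeter groups: the CAT(0) question and Dehn functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $W_n$ be the free product of $n$ groups of order two. We prove that $\mathrm{Out}(W_n)$ and $\mathrm{Aut}(W_n)$ are CAT(0) groups exactly when $n\le3$, answering a question of Ruane and Cunningham. The negative answer holds for every free product of at least four nontrivial finite groups. We also determine the Dehn functions of $\mathrm{Out}(W_n)$ and $\mathrm{Aut}(W_n)$. For $n\ge4$ they are exponential, except that the Dehn function of $\mathrm{Out}(W_4)$ is quadratic. Finally, the loop braid groups on at least four loops have exponential Dehn function, so they are neither CAT(0) nor automatic.

## 1. Introduction

Let $G=G_n=A_1*\dots*A_n$, where the $A_i$ are either all finite and nontrivial, or all infinite cyclic. Let $\mathrm{Aut}^0(G)$ be the group of automorphisms whose restriction to each $A_i$ is conjugation by an element of $G$. Let $\mathrm{Out}^0(G)$ be its image in $\mathrm{Out}(G)$. For finite factors these subgroups have finite index. For $G=F_n$, the group $\mathrm{Aut}^0(F_n)$ is the McCool group, which has finite index in the loop braid group. A group is *CAT(0)* if it acts geometrically, that is, properly and cocompactly by isometries, on a CAT(0) space.

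### Previous work

Ruane asked whether $\mathrm{Out}(W_n)$ is CAT(0) for $n\ge4$ [L2, Question 1]. Cunningham [Cu] raises the question for $\mathrm{Out}(W_n)$, $\mathrm{Out}^0(W_n)$, $\mathrm{Aut}(W_n)$ and $\mathrm{Aut}^0(W_n)$. The following was known.

* The group $\mathrm{Out}(W_3)$ is virtually free, and $\mathrm{Aut}(W_3)\cong\mathrm{Aut}(F_2)$ is CAT(0) by Piggott–Ruane–Walsh [PRW].
* For $n\geq4$, McCullough–Miller space has no equivariant piecewise Euclidean or piecewise hyperbolic CAT(0) metric [Cu]. Lyman [L3] proved the same for the spine of the Outer space of a free product of at least four groups. These theorems each exclude one particular space.
* Gersten's obstruction for $\mathrm{Aut}(F_n)$ [Ge] is the mapping torus of a polynomially growing automorphism. Lyman [L1] showed that every polynomially growing automorphism of $W_n$ has a power whose mapping torus is CAT(0).
* For $n\ge3$, the groups $\mathrm{Aut}(F_n)$ and $\mathrm{Out}(F_n)$ have exponential Dehn function [BV1, BV2, HM, HV]. As Healy [He] notes, the automorphisms used for the lower bound do not come from $W_{n+1}$.

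### Results

**Theorem A.** *Let $G$ be a free product of $n$ nontrivial finite groups. Each of $\mathrm{Out}(G)$ and $\mathrm{Out}^0(G)$ is CAT(0) if and only if $n\le3$. For $n\ge4$, neither $\mathrm{Aut}(G)$ nor $\mathrm{Aut}^0(G)$ is CAT(0).*

Together with [PRW], this answers the question for all four families and all $n$. It also gives a negative answer, for finite factors, to Lyman's question on cubulation [L2, Question 5].

**Theorem B.** *The Dehn functions, as functions of the length $m$, are as follows.*

| | $n=3$ (known) | $n=4$ | $n\ge5$ |
|---|---|---|---|
| $\mathrm{Out}(W_n)$ | $m$ | $m^2$ | $2^m$ |
| $\mathrm{Aut}(W_n)$ | $m^2$ | $2^m$ | $2^m$ |

*The exponential lower bounds hold for every free product of $n$ nontrivial finite groups.*

**Theorem C.** *The Dehn functions of $\mathrm{Aut}^0(F_n)$ for $n\ge4$, and of $\mathrm{Out}^0(F_n)$ for $n\ge5$, are exponential.*

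A group with superquadratic Dehn function is not automatic and is not quasi-isometric to any CAT(0) space. In particular, for $n\ge5$, McCullough–Miller space is not even quasi-isometric to a CAT(0) space. We do not decide whether some smaller finite-index subgroup of $\mathrm{Out}^0(W_4)$ is CAT(0).

**Palindromic automorphisms.** The palindromic automorphism group $\Pi A_n\le\mathrm{Aut}(F_n)$ is the centralizer of the involution that inverts a basis. Equivalently, it is the stabilizer of a Coxeter generator in $\mathrm{Aut}(W_{n+1})$. It therefore maps to $\mathrm{Out}(W_{n+1})$ with kernel of order two and finite-index image. By Theorem B its Dehn function is quadratic for $n=3$ and exponential for $n\ge4$.

The preprint [GK] asserts that this function is exponential for all $n\geq3$. However, the words claimed to be null-homotopic in its Section 4 act on $H_1(F_3)$ as the nontrivial element $A_{kj}^{-2p}$, in the notation of that paper. So that argument gives no lower bound, and the assertion is false for $n=3$.

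## 2. Preliminaries

Conjugation by $g$ means $x\mapsto gxg^{-1}$, and automorphisms are composed as functions. Fix nontrivial elements $a_i\in A_i$, generators when $G$ is $W_n$ or $F_n$. Write $[g;I]$ for the map that conjugates $A_i$ by $g$ for $i\in I$ and fixes the other factors. It is an automorphism if $g$ lies in the subgroup generated by the factors indexed by $I$, or in the subgroup generated by the other factors. Put $x_{ij}=[a_i;j]$.

Dehn functions are taken up to the usual equivalence, and are quasi-isometry invariants. The Dehn function of a retract is at most that of the ambient group. We quote three results.

**(MM)** [MM] For finite factors and $n\geq2$, the group $\mathrm{Out}(G_n)$ acts properly and cocompactly on a contractible simplicial complex of dimension $n-2$. For $n=3$ this is a tree that has trivalent vertices and no leaves. So $\mathrm{Out}(G_3)$ has a nonabelian free subgroup of finite index.

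**(P)** [Mc, Gi] The group $\mathrm{Aut}^0(F_n)$ is presented by the generators $x_{ij}$ and the relations
$$[x_{ij},x_{ik}]=[x_{ij},x_{kl}]=[x_{ij}x_{ik},x_{jk}]=1,$$
where distinct letters denote distinct indices. Adding the relations $x_{ij}^2=1$ gives $\mathrm{Aut}^0(W_n)$. In both cases $\mathrm{Out}^0$ is obtained by adding $\prod_{j\ne i}x_{ij}=1$ for each $i$. In particular $\mathrm{Out}^0(F_3)$ is free of rank three.

**(K)** [Kl, Theorems A and C] Let $X$ be a proper cocompact CAT(0) space containing no isometrically embedded $\mathbb R^3$. Then every compact subset of the Tits boundary $\partial_TX$ has topological dimension at most one.

Killing $A_n$ induces a homomorphism $\rho:\mathrm{Aut}^0(G_n)\to\mathrm{Aut}^0(G_{n-1})$. We also define
$$\rho':\mathrm{Out}^0(G_n)\to\mathrm{Aut}^0(G_{n-1})$$
by applying $\rho$ to a representative that is the identity on $A_n$. Two such representatives differ by conjugation by an element of $A_n$, so $\rho'$ is a well-defined homomorphism.

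**Lemma 2.1.** *Let $n\ge3$. Extension by the identity on $A_n$ makes $\mathrm{Aut}^0(G_{n-1})$ a retract of both $\mathrm{Aut}^0(G_n)$ and $\mathrm{Out}^0(G_n)$. If $G_n$ is $W_n$ or $F_n$, then $\mathrm{Out}^0(G_n)$ is a retract of $\mathrm{Aut}^0(G_n)$.*

*Proof.* The first two retractions are $\rho$ and $\rho'$. For the last statement, consider the subgroup of $\mathrm{Aut}^0(G_n)$ that fixes $a_1$ and induces the identity on the quotient $G_2$. We have $\mathrm{Aut}^0(G_2)=\mathrm{Inn}(G_2)\cong G_2$, and the centralizer of $a_1$ in both $G_2$ and $G_n$ is $\langle a_1\rangle$. Hence this subgroup contains exactly one representative of each outer class. ∎

## 3. Four factors: no CAT(0) action

**Theorem 3.1.** *If the factors are finite, then $\mathrm{Out}^0(G_4)$ is not CAT(0).*

We compute angles between commuting isometries and find a loop that is too short. Translation lengths were used as an obstruction by Gersten [Ge], and short loops in links were used for two-dimensional spaces in [BC, CP, Cu]. Our loop lies in the Tits boundary, so no hypothesis on the dimension or local structure of the space is needed.

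### Cycles of commuting elements

Let $\Gamma$ act geometrically on a CAT(0) space $X$. Then $X$ is proper, and each $g\in\Gamma$ of infinite order has translation length $|g|>0$. The centralizer of $g$ preserves the splitting $\mathrm{Min}(g)=Y\times\mathbb R$ and acts on $\mathbb R$ by translations [BH, II.6.8]. For $f$ commuting with $g$, let $f\cdot g$ be $|g|$ times the signed translation of $f$ on this factor, oriented by $g$.

The number $f\cdot g$ is additive in $f$, so it vanishes when $f$ has finite order. It is invariant under simultaneous conjugation. If $\langle f,g\rangle\cong\mathbb Z^2$, this group acts by translations on a flat plane [BH, II.7.1], and $f\cdot g$ is the inner product of the two translation vectors. We write $\angle(f,g)$ for the angle between them.

**Lemma 3.2.** *Suppose $\Gamma$ also acts properly and cocompactly on a contractible simplicial 2-complex $K$. Let $g_1,\dots,g_r,g_{r+1}=g_1$ be elements with $H_s=\langle g_s,g_{s+1}\rangle\cong\mathbb Z^2$ for all $s$. If $H_1\cap H_s$ has rank at most one for every $s\ne1$, then*
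$$\sum_{s=1}^r\angle(g_s,g_{s+1})\ge2\pi.$$

*Proof.* We first show that $X$ contains no flat $E\cong\mathbb R^3$. The complex $K$ is uniformly contractible and quasi-isometric to $X$. So the restriction to $E$ of a quasi-isometry $X\to K$ is at bounded distance from a continuous map $E\to K$. Define a map $K\to E$ on vertices by a quasi-inverse followed by nearest-point projection, and extend it affinely. The composite $E\to E$ is continuous and at bounded distance from the identity, so it is surjective. But its image lies in a countable union of triangles, a contradiction. Thus (K) applies.

Let $E_s$ be a flat plane on which $H_s$ acts by translations. The circle $\partial E_s$ contains an arc of length $\angle(g_s,g_{s+1})$ joining the attracting endpoints of $g_s$ and $g_{s+1}$. These arcs form a loop $\gamma$ in $\partial_TX$.

Suppose that $\partial E_1$ and $\partial E_s$ share two distinct non-antipodal points. By convexity, the distance to $E_s$ is bounded on a sector of $E_1$. By properness, the elements of $H_1$ that move a base point of $E_1$ into this sector lie in finitely many cosets of $H_1\cap H_s$. So that group has rank two, and $s=1$. Consequently the first arc meets the others in finitely many points, and it has a subarc $J$ disjoint from them. Wrap $J$ once around $S^1$ and send the rest of $\gamma$ to a point. This gives a map $\mathrm{im}(\gamma)\to S^1$ under which $\gamma$ has degree one.

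Suppose that $\gamma$ has length less than $2\pi$. Then it lies in the open $\pi$-ball about one of its points. Since $\partial_TX$ is CAT(1), this ball is contractible [BH, II.9.20, II.1.4]. The image of a null-homotopy of $\gamma$ is compact, so it has dimension at most one by (K). Our map to $S^1$ therefore extends over that image [HW, Theorem VI.4]. This contradicts degree one. ∎

### Proof of Theorem 3.1

Suppose that $\Gamma=\mathrm{Out}^0(G_4)$ acts geometrically on a CAT(0) space. By (MM), Lemma 3.2 applies. For $\{i,j,k,l\}=\{1,2,3,4\}$ put
$$p_{kl}=\big|[a_ia_j;l]\big|,\qquad h_{kl}=\arctan(p_{kl}/p_{lk}).$$
The order of $i,j$ does not matter, because $[a_ia_j;l]$ and $[a_ja_i;l]$ are conjugate. These elements have infinite order, as Step 1 shows. Thus $h_{kl}\in(0,\pi/2)$ and
$$h_{kl}+h_{lk}=\pi/2.\tag{1}$$

**Claim.** For each $l$, at least two of the three numbers $h_{kl}$ are at least $\pi/3$.

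By the claim, at least eight of the twelve numbers $h_{kl}$ exceed $\pi/4$. By (1), at most six do. So it suffices to prove the claim, and by symmetry we may take $l=4$. Write $p_k=p_{k4}$ and $h_k=h_{k4}$.

**Step 1: twists.** Let $A=A_1*A_2*A_3$. Regard $\mathrm{Aut}^0(A)$ as a subgroup of $\Gamma$ by Lemma 2.1, and let $\iota_g\in\mathrm{Aut}^0(A)$ be conjugation by $g\in A$. An automorphism of $A$ that fixes $g$ commutes with $\iota_g$.

Let $(i,j,k)$ be any ordering of $\{1,2,3\}$, and write $(a,b,c)=(a_i,a_j,a_k)$. Define
$$R_{ab}=[(ab)^{-1};k],\qquad T_{ab}=[ab;\{i,j\}]=\iota_{ab}R_{ab},\qquad Q=\iota_{abc}.$$
Define $R_{bc},T_{bc},R_{ca},T_{ca}$ by cyclic permutation. For $r\ne0$,
$$T_{bc}^r(ab)=a(bc)^rb(bc)^{-r}\ \text{ is not conjugate to }ab,\tag{2}$$
because its cyclically reduced form has at least four syllables. So $T_{bc}$ has infinite order in $\mathrm{Out}(A)$, and by symmetry so do $T_{ab}$ and $R_{ab}$. Hence $\langle\iota_{ab},R_{ab}\rangle\cong\mathbb Z^2$.

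In $\Gamma$ we have $\iota_{ab}=[(ab)^{-1};4]$. Thus $|\iota_{ab}|=p_{k4}$ and $|R_{ab}|=p_{4k}$. The finite-order elements $\iota_a$ and $\iota_b$ commute with $R_{ab}$, so $\iota_{ab}\cdot R_{ab}=0$. It follows that
$$\angle(R_{ab},T_{ab})=h_k,\qquad |T_{ab}|\sin h_k=p_k,\qquad \iota_{ab}\cdot T_{ab}=p_k^2.$$
The finite-order element $\iota_c$ commutes with $T_{ab}$. Therefore, for every ordering,
$$\iota_{abc}\cdot T_{ab}=\iota_{cab}\cdot T_{ab}=p_k^2.\tag{3}$$

**Step 2: a lantern relation.** Put $T^*=\iota_aT_{ca}\iota_a^{-1}=\iota_{ac}R_{ca}$ and $\Phi=T_{ab}T_{bc}$. Direct computation gives
$$\Phi(ac)=abcab^{-1}a^{-1},\qquad \Phi(ca)=aba^{-1}ca^2b^{-1}a^{-1}.$$
The following table lists the conjugating element on each factor.

| | $A_i$ | $A_j$ | $A_k$ |
|---|---|---|---|
| $\Phi$ | $ab$ | $aba^{-1}cab$ | $aba^{-1}c$ |
| $T^*$ | $ac$ | $ac(ca)^{-1}$ | $ac$ |
| $\Phi T^*$ | $(abc)a$ | $(abc)b$ | $(abc)c$ |

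In each column, the last entry is $\Phi(\text{second entry})$ times the first entry. Thus
$$T_{ab}T_{bc}T^*=Q\kappa,\qquad\text{where }\kappa=[a;i][b;j][c;k]\text{ has finite order}.$$
Each of $T_{ab},T_{bc},T^*,\kappa$ commutes with $Q$. By (3) we have $T_{ab}\cdot Q=p_k^2$ and $T_{bc}\cdot Q=p_i^2$, and also $T^*\cdot Q=T_{ca}\cdot\iota_{bca}=p_j^2$. Hence
$$|Q|^2=p_1^2+p_2^2+p_3^2,$$
whatever the ordering. Define $u_k=p_k/|Q|$ and $\delta_k=\arcsin(u_k\sin h_k)\in(0,\pi/2)$. Then
$$u_1^2+u_2^2+u_3^2=1,\qquad \angle(T_{ab},Q)=\tfrac\pi2-\delta_k,\qquad \angle(Q,T_{bc})=\tfrac\pi2-\delta_i.$$

**Step 3: a hexagon.** The element $\iota_a$ commutes with $T_{bc}$ and with $R_{ab}$. So consecutive terms of the cyclic sequence
$$T_{ab},\quad Q,\quad T_{bc},\quad \iota_a^{-1}Q\iota_a,\quad \iota_a^{-1}T_{ab}\iota_a,\quad R_{ab}$$
generate groups $H_1,\dots,H_6\cong\mathbb Z^2$. The six angles are
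$$\tfrac\pi2-\delta_k,\quad\tfrac\pi2-\delta_i,\quad\tfrac\pi2-\delta_i,\quad\tfrac\pi2-\delta_k,\quad h_k,\quad h_k.$$

The group $H_1$ fixes the conjugacy class of $ab$, so (2) gives $H_1\cap H_2=\langle Q\rangle$. The groups $H_3,H_4,H_5,H_6$ meet $\mathrm{Inn}(A)$ in the cyclic groups generated by $\iota_{bca},\iota_{bca},\iota_{ba},\iota_{ab}$ respectively. By normal forms, none of them contains a nontrivial power of $Q$. So each meets $H_1$ in rank at most one. Lemma 3.2 now gives
$$h_k\ge\delta_k+\delta_i\qquad\text{for all distinct }i,k\in\{1,2,3\}.\tag{4}$$

**Step 4: trigonometry.** Renumber so that $\delta_1\ge\delta_2\ge\delta_3$. Put $\sigma=\delta_1+\delta_2$, which is less than $\pi/2$ by (4). Put $U_s=\sin\delta_s/\sin\sigma$ for $s=1,2$. Since $u_k=\sin\delta_k/\sin h_k$, inequality (4) gives
$$u_1\le U_1,\qquad u_2\le U_2,\qquad u_3\le\frac{\sin\delta_3}{\sin(\delta_1+\delta_3)}\le U_2.$$
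The last inequality holds because $x\mapsto\sin x/\sin(\delta_1+x)$ is increasing. The identity $\sin^2(x+y)=\sin^2x+\sin^2y+2\sin x\sin y\cos(x+y)$ yields
$$U_1^2+U_2^2+2U_1U_2\cos\sigma=1=u_1^2+u_2^2+u_3^2\le U_1^2+2U_2^2.$$
So $\cos\sigma\le U_2/(2U_1)\le1/2$. By (4), $h_1,h_2\ge\sigma\ge\pi/3$. This proves the claim and the theorem. ∎

## 4. The exponential lower bound

**Proposition 4.1.** *For finite or infinite cyclic factors, the Dehn function of $\mathrm{Aut}^0(G_4)$ is at least exponential.*

The loops below have the same shape as those of Bridson–Vogtmann [BV1]. We detect their area in a retract.

*Proof.* **The retract.** Let $A=G_3$, and let $M$ be the group of pairs $(\alpha,\beta)\in\mathrm{Aut}^0(A)^2$ with the same outer class. Consider the homomorphism
$$\mathrm{Aut}^0(G_4)\to M,\qquad \varphi\mapsto\big(\rho(\varphi),\rho'([\varphi])\big).$$
The automorphisms that restrict to some $\alpha\in\mathrm{Aut}^0(A)$ on $A$, and to conjugation by some $w\in A$ on $A_4$, form a subgroup. Such an automorphism maps to $(\alpha,\iota_w^{-1}\alpha)$. Since $A$ has trivial centre, this subgroup maps isomorphically onto $M$. So $M$ is a retract.

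By (MM) or (P), the group $\mathrm{Out}^0(A)$ has a nonabelian free subgroup $O$ of finite index. Lift $O$ to $\mathrm{Aut}^0(A)$. Then $M$ has the finite-index subgroup
$$M'=(A\times A)\rtimes O,$$
where $O$ acts diagonally. It suffices to prove the lower bound for $M'$.

**Exponential growth.** Read the indices of factors modulo 3. Let $\varphi_0=\mathrm{id}$ and $\varphi_{k+1}=\varphi_k\circ[a_{k+2};k]$. Consider the Bass–Serre tree of the splitting of $A$ as a path with vertex groups $A_0,A_1,A_2$ and trivial edge groups. Let $q_k$ be the vertex fixed by $\varphi_k(A_k)$, and let $d_k=d(q_k,q_{k+1})$.

We have $q_{k+3}=\varphi_k(a_{k+2})q_k$, and $\varphi_k(a_{k+2})$ fixes $q_{k+2}$ but no edge. By induction, $q_{k+1}$ lies strictly between $q_k$ and $q_{k+2}$, and
$$d_{k+2}=d_k+d_{k+1}.$$
Put $z=a_0a_1$. The translation length of $\varphi_3^k(z)=\varphi_{3k}(z)$ is $2d_{3k}$, which grows exponentially. Some positive power of $\varphi_3$ has the same outer class as an element $\psi\in O$. So the word length of $\psi^k(z)$ in $A$ grows exponentially in $k$.

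**The loops.** Present $M'$ using a finite presentation of $A\times A$, a basis of $O$, and the relations $tgt^{-1}=t(g)$ for basis letters $t$ and generators $g$ of $A\times A$. Let $u$ be the reduced word for $\psi^k$, and let $t$ be its first letter. Choose a basis letter $s\ne t^{\pm1}$ and put $v=su$. Then $y=u(z)$ and $y'=v(z)$ both have length exponential in $k$.

Let $z_1,z_2$ be fixed words for $(z,1)$ and $(1,z)$. The word
$$(uz_1u^{-1})(vz_2v^{-1})(uz_1^{-1}u^{-1})(vz_2^{-1}v^{-1})$$
is trivial in $M'$, and its length is at most linear in $k$. Exactly four of its edges project to the edge $[1,t]$ of the Cayley tree of $O$. Their endpoints over the vertex $1$ are
$$(1,1),\quad(y,1),\quad(y,y'),\quad(1,y').$$
These points are pairwise exponentially far apart in $A\times A$.

In any van Kampen diagram, the $t$-corridor that starts at one of the four edges ends at another. One side of this corridor is a path in the Cayley graph of $A\times A$ between two of the four points. Each cell of the corridor contributes boundedly many edges to that path. So the diagram has exponentially many cells. ∎

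## 5. The exponential upper bound

**Proposition 5.1.** *If $G$ is $W_n$ or $F_n$, the Dehn function of $\mathrm{Aut}^0(G)$ is at most exponential.*

*Proof.* We use a form of Stallings folding [St]. Let $S$ be the finite generating set consisting of all $[a_i^{\pm1};D]$ with $i\notin D$. We fill loops using the relations of length at most four in $S$.

A *marked tree* $\tau$ is a finite tree with vertices $v_0,\dots,v_n$, not necessarily distinct, whose oriented edges are labelled by elements $a_i^{\pm1}\in G$. Reversing an edge inverts its label. Let $w_i$ be the label of the path from $v_0$ to $v_i$, and define an endomorphism by $\varphi_\tau(a_i)=w_ia_iw_i^{-1}$. There are two *moves*, each of which lowers the number of edges by one.

* *Fold:* identify two distinct edges that leave the same vertex and have the same label.
* *Collapse:* contract an edge that is labelled $a_i^{\pm1}$ and is incident to $v_i$.

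A fold does not change $\varphi_\tau$. For a collapse, orient the edge away from $v_0$. Let $a_i^\epsilon$ be its label, and let $u$ label the path from $v_0$ to its initial vertex. Then $\varphi_\tau(a_i)=ua_iu^{-1}$. Let $D$ be the set of $j\ne i$ such that the edge separates $v_j$ from $v_0$. For $j\in D$ the collapse replaces $w_j$ by $ua_i^{-\epsilon}u^{-1}w_j$. So it replaces $\varphi_\tau$ by $\varphi_\tau\circ[a_i^{-\epsilon};D]$.

The moves have the *diamond property*: two trees obtained from $\tau$ by one move each can be taken to a common tree by at most one further move each. Moves on disjoint sets of edges commute. For two distinct folds that share an edge, either order identifies the same three edges. Finally, suppose that one move folds $e$ with $e'$ and the other collapses $e$. After the fold we collapse the common edge, and after the collapse we collapse $e'$. The results agree.

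Now take a trivial word in $S$. At linear cost, rewrite it as $s_1\cdots s_m$ with each $s_k$ of the form $x_{ij}^{\pm1}$. We build trees $\tau_0,\dots,\tau_m$. Each is a wedge at $v_0$ of $n$ legs that spell possibly unreduced words $w_1,\dots,w_n$ and end at $v_1,\dots,v_n$. Let $\tau_0$ be a point. If $s_k=x_{ij}^\epsilon$, obtain $\tau_k$ from $\tau_{k-1}$ by replacing $w_j$ with $w_ia_i^\epsilon w_i^{-1}w_j$. Then $\varphi_{\tau_k}=s_1\cdots s_k$, and $\tau_m$ has $N\le n3^m$ edges.

There are two sequences of $N$ moves from $\tau_m$ to a point.

1. We can pass from $\tau_k$ to $\tau_{k-1}$ by folding the new copy of $w_i$ onto the $i$th leg, collapsing the edge $a_i^\epsilon$, and folding $w_i^{-1}$ back along that leg. Along the resulting sequence, the automorphisms $\varphi_\tau$ trace our loop backwards, with pauses.
2. Alternatively, first fold as long as possible. Since $\varphi_{\tau_m}=\mathrm{id}$, each $w_i$ lies in $\langle a_i\rangle$. So the path from $v_0$ to $v_i$ now has only labels $a_i^{\pm1}$. Collapse these paths, starting from the $v_i$. All the marked vertices are then at $v_0$, and we collapse the remaining edges into $v_0$ one at a time. Along this sequence $\varphi_\tau$ is always the identity.

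Use these two sequences as the top and left sides of an $N\times N$ grid. Fill in the grid using the diamond property, so that each rightward or downward step is a move or an isomorphism. The bottom and right sides consist of one-point trees. Applying $\tau\mapsto\varphi_\tau$ fills our loop with $N^2\le n^29^m$ relations of length at most four. ∎

## 6. The Dehn function of $\mathrm{Out}(W_4)$

**Theorem 6.1.** *The group $\Gamma=\mathrm{Out}^0(W_4)$ satisfies a quadratic isoperimetric inequality.*

By Theorem 3.1, no equivariant choice of shapes for the cells of a Cayley complex is nonpositively curved. We instead let the shape of a cell depend on its neighbours in a given diagram. The angles will then be nonpositively curved, and the edge lengths will agree except along linearly many edges. The next lemma shows that this suffices. It adapts the integral-geometric approach to isoperimetric inequalities used by Croke [Cr].

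### 6.1 Discs with mismatched edges

Let $D$ be a disc subdivided into finitely many embedded *tiles*. Each tile is identified with a convex Euclidean polygon, in which angles equal to $\pi$ are allowed, and tiles are glued affinely along edges. An interior edge is *mismatched* if its two tiles give it different lengths.

**Lemma 6.2.** *Suppose the angle sum $\theta_v$ is at least $2\pi$ at every interior vertex $v$. Let $L$ be the sum of the lengths of the boundary edges and of both lengths of each mismatched edge. Then the total area of the tiles is at most $L^2/2\pi$.*

*Proof.* Cut along the mismatched edges and delete the vertices. The result is a flat surface $F$ whose boundary has length $L$.

A straight line in $F$ cannot close up or cross itself, and two straight lines cannot cross twice. Otherwise there would be a subdisc of $D$ bounded by straight arcs with at most two corners. The Gauss–Bonnet formula involves only angles, so it applies despite the mismatches. It says that the exterior angles sum to $2\pi+\sum(\theta_v-2\pi)\ge2\pi$, where $v$ runs over the vertices inside the subdisc. But each exterior angle is less than $\pi$.

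In particular a straight line crosses each edge at most once. So almost every unit tangent vector lies on an oriented *chord*, that is, a straight segment with both ends on $\partial F$. Give the set of oriented chords the measure $d\mu=\sin\vartheta\,d\vartheta\,ds$, where $s\in\partial F$ is the initial point and $\vartheta\in(0,\pi)$ is the initial angle. Its total mass is $2L$. The straight-line flow preserves Liouville measure. This gives the formulas of Santaló and Crofton:
$$\int\mathrm{length}(\gamma)\,d\mu(\gamma)=2\pi\,\mathrm{Area}(F),\qquad \int\#(\gamma\cap\sigma)\,d\mu(\gamma)=4\,\mathrm{length}(\sigma),$$
where $\sigma$ is any chord. The second integrand is at most one almost everywhere, so every chord has length at most $L/2$. The first formula now gives $2\pi\,\mathrm{Area}(F)\le L^2$. ∎

### 6.2 Minimal diagrams

By (P),
$$\Gamma=\big\langle x_{ij}\ \big|\ x_{ij}^2,\ \ x_{ij}x_{ik}x_{il},\ \ [x_{ij},x_{kl}]\ \text{ for }\{i,j,k,l\}=\{1,2,3,4\}\big\rangle.$$
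Call $i$ the *colour* of $x_{ij}$, and $j$ its *target*. The abelianization is $(\mathbb Z/2)^8$. It shows that the twelve generators are distinct, and that the three of colour $i$ generate a Klein four-group $V_i$.

Take the Cayley graph with unoriented edges. Attach a *square* to each coset of each $\langle x_{ij},x_{kl}\rangle$. Each coset of $V_i$ spans a complete graph on four vertices. Attach a *coloured cell* of colour $i$ to each embedded cycle in that graph. Coloured cells are triangles or quadrilaterals, and we reserve the word "square" for commutator cells. The resulting complex $Y$ is simply connected, and $\Gamma$ acts on it properly and cocompactly.

It suffices to fill an embedded loop of length $m$ in $Y$ with $O(m^2)$ cells. Choose a van Kampen diagram $D$ for the loop that minimizes the sum of the perimeters of its cells. Then $D$ is a disc and its cells are embedded. We record three properties.

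* Two squares that share an edge have different images in $Y$, since otherwise they cancel.
* Two coloured cells never share an edge. Otherwise, deleting that edge leaves a region bounded by a closed walk in one of the complete graphs. A closed walk of length $r$ decomposes into embedded cycles and backtracks, so it has a filling of total perimeter at most $r$. This lowers the total perimeter by at least two.
* A row of squares, glued in succession along opposite edges, embeds in $Y$ and hence in $D$. Indeed, up to renaming, its long sides read $x_{12}x_{21}x_{12}\cdots$ and its cross edges are labelled $x_{34}$. The element $x_{12}x_{21}=T_{a_1a_2}$ has infinite order by Section 3, and $x_{34}\notin\langle x_{12},x_{21}\rangle$ by abelianizing.

A *run* at an interior vertex is a maximal sequence of consecutive squares around it. The edge labels in a run trace a non-backtracking walk in a 4-cycle $(x_{ij},x_{kl},x_{ji},x_{lk})$. So a vertex surrounded by squares meets a multiple of four of them. Also, a run of length two is bounded by edges labelled $x_{ij}$ and $x_{ji}$ for some $i,j$.

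An interior vertex has

* *type (4)* if it meets four squares and no other cell;
* *type (1,1)* if it meets exactly two coloured cells, separated by two runs of length one;
* *type (1,2)* if it meets exactly two coloured cells, both triangles, separated by runs of lengths one and two.

Call an edge path $e_1\cdots e_r$, with $r\geq1$, *straight* if each $e_s$ lies on a triangle, each intermediate vertex has type (1,2), and consecutive edges bound the run of length two at their common vertex.

**Lemma 6.3.**

(a) *The two ends of a straight path are not both of type (1,1). In particular, a triangle has at most one vertex of type (1,1).*

(b) *If a square forms a run by itself at both ends of one of its edges, then those ends are not both of type (1,2).*

*Proof.* (a) Suppose both ends have type (1,1). The path has a row of squares on one side and triangles $\Delta_1,\dots,\Delta_r$ on the other. After renaming, the labels of the $e_s$ alternate between $x_{12}$ and $x_{21}$, and all cross edges of the row are labelled $x_{34}$.

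List the other edges of the triangles in order as $f_1,f_1',\dots,f_r,f_r'$. All have target 3 or 4. The targets of $f_s$ and $f_s'$ differ because they lie on one triangle. The targets of $f_s'$ and $f_{s+1}$ differ because they are adjacent sides of a square. So one of $f_1,f_r'$ has target 3. At that end of the path, the second coloured cell contains a cross edge $x_{34}$, so it has colour 3. Thus some square has an edge of target 3 adjacent to an edge of colour 3. This is impossible.

(b) Suppose both ends have type (1,2). Let the edge have colour $i$, and let $k$ be the other colour of the square. At each end the two triangles have colours $i$ and $k$, so the run of length two is bounded by $x_{ik}$ and $x_{ki}$. Hence the triangle on our edge has both of its other sides labelled $x_{ik}$. This is impossible. ∎

### 6.3 Angles

Give the coloured cells the following shapes.

* A quadrilateral has four right angles and sides of length 1.
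* A triangle with a vertex of type (1,1) has sides $1,1,\sqrt2$, with the right angle at that vertex.
* Every other triangle is equilateral with side 1.

Give every corner of every square the angle $\pi/2$. All angles are multiples of $\pi/12$ and are at least $\pi/4$.

Consider an interior vertex $v$. If it meets at least four squares, then $\theta_v\ge2\pi$, with equality only in type (4). Otherwise it meets at least two coloured cells, since the four labels in each 4-cycle above have distinct colours. With three coloured cells, $\theta_v\ge9\pi/4$. With two coloured cells and two squares, $v$ has type (1,1) and $\theta_v=2\pi$. With two coloured cells and three squares, $\theta_v\ge2\pi$, with equality only in type (1,2) with both triangle angles equal to $\pi/4$.

So $\theta_v\ge2\pi$ at all interior vertices. Call a vertex *regular* if it is interior and $\theta_v=2\pi$, and *singular* otherwise. By Gauss–Bonnet,
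$$\sum_{v\text{ interior}}(\theta_v-2\pi)+\sum_{v\in\partial D}\theta_v=(m-2)\pi.$$
At a singular interior vertex we have $\theta_v-2\pi\geq\pi/12$, and hence $\theta_v\le25(\theta_v-2\pi)$. So the total angle at singular vertices is at most $25\pi m$. Call a square *bad* if it has a singular vertex, and *good* otherwise. There are at most $50m$ bad squares.

### 6.4 Lengths

A *border edge* is an edge shared by a square and a coloured cell. Until the squares are given shapes, its length means its length in the coloured cell. The description of regular vertices gives the following.

$(*)$ A border edge with regular ends has length 1 if one end has type (1,1). Otherwise both ends have type (1,2), and it is a hypotenuse, of length $\sqrt2$.

Call a good square

* *isolated* if all four of its edges are border edges;
* *thin* if it has two opposite border edges and is not isolated;
* *fat* otherwise.

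Suppose two good squares share an edge. At each end of that edge, their other two edges are both border edges (type (1,2)) or neither is (type (4)). Hence the two squares are both thin or both fat. We now give shapes to the squares.

**Bad and isolated squares** have side 1. By Lemma 6.3(b) and $(*)$, an isolated square has no mismatched edge.

**Thin squares.** These form maximal rows, which we call *strips*. The two long sides of a strip consist of border edges, and their intermediate vertices have type (1,2). By $(*)$, all edges on a long side have length $\sqrt2$, except possibly the first and the last. So the lengths of the two sides differ by less than 1.

Erase the interior cross edges of the strip and make it a single rectangular tile of width 1. Give the edges on its long sides their lengths from the coloured cells. If the two totals differ, lengthen one edge of the tile on the shorter side. No angle sum changes. Each end edge is matched: it lies on a bad square, or else it is a border edge of length 1, by Lemma 6.3(b) and $(*)$.

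If neither end of the strip lies on a bad square, no lengthening is needed. In that case the strip has $r\ge2$ squares and its long sides are straight paths. Each end edge has a vertex of type (1,1) by Lemma 6.3(b), and each long side has at most one by Lemma 6.3(a). So each long side has exactly one, and both have length $1+(r-1)\sqrt2$.

There are $O(m)$ other strips, and each has at most one mismatched edge.

**Fat squares** have side $\sqrt2$. If a fat square has just one border edge, both ends of that edge have type (1,2), so it is matched. A fat square with two border edges has them adjacent. Call it a *corner square*, and call their common vertex its *tip*. We show that there are $O(m)$ corner squares.

First, the tip has type (1,1). The other ends of the two border edges have type (1,2). If the tip also had type (1,2), both edges would be hypotenuses. The third vertices of their triangles would then have type (1,1). These vertices would be joined by a straight path of length two through the tip, contrary to Lemma 6.3(a).

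Now start at a corner square and follow the row of squares along one of its border edges, away from the tip. As long as the squares are good, they are fat, and the border edge extends to a straight path alongside them. If the row ended at a border edge before reaching a bad square, its last square would be a corner square. The straight path would then join two tips, contrary to Lemma 6.3(a). Since rows are embedded, the row therefore reaches a bad square.

The first bad square in the row and the edge through which the row enters it determine the original corner square: follow the row backwards to the first border edge. So there are at most four corner squares for each bad square.

### 6.5 Proof of Theorem 6.1

Every mismatched edge lies on a bad square or a corner square, or is the lengthened edge of a strip that ends on a bad square. So there are $O(m)$ mismatched edges. All edge lengths are less than 3. By Lemma 6.2, the total area of the tiles is $O(m^2)$.

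A strip of $r$ squares has area at least $r$, and every other cell has area at least $\sqrt3/4$. Hence $D$ has $O(m^2)$ cells. ∎

## 7. Proofs of the main theorems

**Theorems B and C.** Proposition 4.1 and Lemma 2.1 give exponential lower bounds for $\mathrm{Aut}^0(G_n)$ when $n\ge4$, and for $\mathrm{Out}^0(G_n)$ when $n\ge5$. For $W_n$ and $F_n$, Proposition 5.1 and Lemma 2.1 give the matching upper bounds. The groups $\mathrm{Out}(W_4)$ and $\mathrm{Aut}(W_3)$ satisfy quadratic upper bounds, by Theorem 6.1 and [PRW] respectively. Both contain $\mathbb Z^2$, so they are not hyperbolic, and their Dehn functions are exactly quadratic. The group $\mathrm{Out}(W_3)$ is virtually free. ∎

**Theorem A.** For $n\le3$, the groups $\mathrm{Out}(G)$ and $\mathrm{Out}^0(G)$ act geometrically on a point or a tree. For $n=4$, Theorem 3.1 excludes both, since a geometric action restricts to a geometric action of any finite-index subgroup. In all remaining cases the Dehn function is at least exponential, whereas CAT(0) groups satisfy a quadratic isoperimetric inequality [BH, III.Γ.1.6]. ∎
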